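# The Friedlander–Nadirashvili invariant detects boundaries of handlebodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed manifold of dimension $n\ge3$ has the same Friedlander–Nadirashvili invariant as $S^n$ if and only if it is diffeomorphic to $S^n$ or to a connected sum of linear $S^{n-1}$-bundles over the circle. This disproves the Karpukhin–Medvedev cobordism conjecture in every dimension $n\ge 3$, and shows that the invariant detects every exotic sphere. We also answer, for $n\ge3$, a question of Jammes on the Möbius volume.

## 1. Introduction

Throughout, $M$ is a smooth closed connected $n$-manifold, not necessarily orientable, and $\omega_n=\operatorname{Vol}(S^n)$. The conformal eigenvalues and the Friedlander–Nadirashvili invariants are
$$\Lambda_m(M,[g])=\sup_{h\in[g]}\lambda_m(h)\operatorname{Vol}(h)^{2/n},\qquad I_m(M)=\inf_{[g]}\Lambda_m(M,[g]).$$

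### Previous results

Friedlander and Nadirashvili [FN] proved that $I_1(M)\ge I_1(S^n)=n\omega_n^{2/n}$; see also [EI, CE]. Jammes [J] bounded $I_1(M)$ above in terms of $n$.

For $n\ge3$, Petrides [P2] proved that $\Lambda_1(M,[g])>n\omega_n^{2/n}$ unless $(M,[g])$ is the round sphere. Vinokurov [V] proved that $\Lambda_1$ is attained by a possibly degenerate metric induced by an $n$-harmonic map. These results concern a single conformal class and give no strict inequality for the infimum.

For surfaces, Girouard [G], Petrides [P1] and Karpukhin–Medvedev [KMed] showed that $I_1(M)=8\pi$ exactly when $M$ is null-cobordant. This led to the following conjecture.

**Conjecture** [KMed, §1.3]. The $I_m$ are cobordism invariants. In particular, $I_m(M)=I_m(S^n)$ whenever $M$ is null-cobordant.

To my knowledge, no manifold of dimension $n\ge3$ was known to satisfy $I_1(M)\ne I_1(S^n)$.

### New results

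A *handlebody of genus $k$* is an $(n+1)$-ball with $k$ one-handles attached. Its boundary is a connected sum of $k$ linear $S^{n-1}$-bundles over $S^1$, and is the standard sphere when $k=0$.

**Theorem A.** Let $n\ge3$.

1. If $M$ bounds a handlebody, then $I_1(M)=I_1(S^n)$.
2. For every $k\ge0$ there is $\varepsilon(n,k)>0$ with the following property. Suppose $\pi_1(M)$ is generated by $k$ elements together with elements of finite order, and $I_1(M)<I_1(S^n)+\varepsilon(n,k)$. Then $M$ is diffeomorphic to the boundary of a handlebody of genus at most $k$.

**Corollary.** In every dimension $n\ge3$, neither $I_1$ nor $I_2$ is a cobordism invariant. If $\pi_1(M)$ is finite and $M$ is not diffeomorphic to $S^n$, then $I_1(M)\ge I_1(S^n)+\varepsilon(n,0)$. This applies to every exotic sphere.

*Proof.* The torus $T^n$ bounds, but its fundamental group is not free. Hence $I_1(T^n)>I_1(S^n)$. Moreover, $I_2(M)^{n/2}\ge I_1(M)^{n/2}+n^{n/2}\omega_n$ by [CE], while $I_2(S^n)^{n/2}\le2n^{n/2}\omega_n$ by [K]. The remaining claim is the case $k=0$. ∎

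The *Möbius volume* of $M$ is $V_{\mathcal M}(M)=\inf_\phi\sup_\gamma\operatorname{Vol}(\gamma\circ\phi)$. Here $\phi$ ranges over immersions into spheres of any dimension, and $\gamma$ over Möbius transformations. Jammes [J] asked whether $V_{\mathcal M}(M)=\omega_n$ characterizes the sphere.

**Theorem B.** For $n\ge3$ there is $\varepsilon(n)>0$ such that $V_{\mathcal M}(M)<\omega_n+\varepsilon(n)$ implies that $M$ is diffeomorphic to $S^n$.

Both theorems rest on a filling theorem, which assumes no curvature bound on $M$.

**Theorem C.** Let $n\ge3$ and $L\ge2$. If $\Lambda_1(M,[g])-n\omega_n^{2/n}$ is sufficiently small in terms of $n$ and $L$, then $M$ is diffeomorphic to the strictly convex boundary of a closed domain in a complete connected Riemannian manifold $X^{n+1}$. The sectional curvatures of $X$ lie within $1/L$ of $-1$, and every loop in $X$ of length at most $L$ is contractible.

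The domain is not claimed to be compact. The constants are not explicit, and I do not know whether $\varepsilon(n,k)$ can be taken independent of $k$.

### Method

We start from the idea of Karpukhin and Métras [KMét]: vary a density independently of the conformal factor, and use Hahn–Banach to produce maps governed by the conformally invariant $n$-energy. They apply this at an extremal metric. We apply it globally, with an arbitrary balancing condition.

The resulting maps let us improve almost conformal maps $M\to S^n$. The space of these "bubbles" then looks locally like hyperbolic space and has $M$ as an end. This picture is modelled on Donaldson's instanton collar [D], and uses the $L^2$ embedding of Besson–Courtois–Gallot [BCG].

### Notation

From now on $n\ge3$. For $f:M\to\mathbb R^N$, using the Hilbert–Schmidt norm, put
$$|Df|=n^{-1/2}|df|,\qquad dx=\omega_n^{-1}dv_g,\qquad \mathcal E(f)=\int|Df|^n\,dx .$$
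Also put
$$E(M,g)=\big(\Lambda_1(M,[g])/(n\omega_n^{2/n})\big)^{n/2}.$$
On $S^n$ we write $\sigma$ for the probability measure $dx$. The form $\int|DF|^2d\sigma$ has eigenvalue $0$ on constants and $1$ on linear functions. Its other eigenvalues exceed $2$.

## 2. Duality

In this section, integrals and norms refer to $dv_g$ unless indicated otherwise, and $q=n/(n-2)$.

The first lemma is a global form of the fact that extremal densities are constant [KMét, §3.1]. It also follows from [V]. We give a short proof which, like [P2], uses a Yamabe-type equation.

**Lemma 1.** Let $w,V$ be smooth and positive. If $\int(w|df|^2-Vf^2)\ge0$ on a codimension-one subspace of $C^\infty(M)$, then $\int V\le\Lambda_1(M,[g])\|w\|_q$.

*Proof.* Replacing $g$ by $w^{2/(n-2)}g$, and keeping the measure $V\,dv_g$, we may assume $w=1$. With $\Delta\ge0$, the equation
$$\Delta\varphi=V\varphi-\varphi^{(n+2)/(n-2)}$$
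has small constants as subsolutions and large constants as supersolutions. It therefore has a smooth positive solution. For $h=\varphi^{4/(n-2)}g$, integration by parts gives
$$\int(|df|_h^2-f^2)\,dv_h=\int\big(|d(\varphi f)|^2-V(\varphi f)^2\big).$$
Thus $\lambda_1(h)\ge1$, so $\operatorname{Vol}(h)^{2/n}\le\Lambda_1$. Dividing the equation by $\varphi$ and integrating gives
$$\int V=\int\varphi^{4/(n-2)}-\int\frac{|d\varphi|^2}{\varphi^2}\le\operatorname{Vol}(h)^{2/n}\operatorname{Vol}(g)^{1/q}.\qquad∎$$

**Proposition 2.** Let $\nu$ be a probability measure with bounded density, and let $E'>E(M,g)$. There is a smooth map $\Phi:M\to\mathbb R^N$, for some $N$, with
$$|\Phi|\ge1,\qquad\int\Phi\,d\nu=0,\qquad\mathcal E(\Phi)<E'.$$

*Proof.* Put $\Lambda=n(\omega_nE')^{2/n}>\Lambda_1$. The pairs $(|\Phi|^2,|d\Phi|^2)$ with $\int\Phi\,d\nu=0$ and $N$ arbitrary form a convex cone in $C(M)\times L^{n/2}(M)$. We must show that it meets the open convex set $\{(a,b):\min a>1,\ \|b\|_{n/2}<\Lambda\}$.

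Otherwise, Hahn–Banach gives a nonzero measure $m\ge0$ and $w\in L^q$ such that $m(M)\ge\Lambda\|w\|_q$ and
$$\int f^2\,dm\le\int w|df|^2\qquad\text{whenever }\int f\,d\nu=0.\tag{1}$$
We may replace $w$ by $|w|$.

To smooth $m$ and $w$, embed $M$ in Euclidean space and let $\phi_y(x)$ be the point of $M$ nearest to $x+y$. For $|y|\le\tau$ small, $\phi_y$ is a diffeomorphism. If $\int f\,d\nu=0$, then $c=\int f\circ\phi_y\,d\nu$ satisfies $|c|\le C\tau\|df\|_2$. Applying (1) to $f\circ\phi_y-c$ gives
$$\int f^2\,d(\phi_y)_*m\le\int\big((1+C\tau)\,w\circ\phi_y^{-1}+C\tau\big)|df|^2 .$$
Average over $y$ against a smooth bump function, and add the Poincaré inequality $\tau\int f^2\le C\tau\int|df|^2$. The maps $y\mapsto\phi_y(x)$ are submersions, so we obtain smooth positive $w',V$ satisfying the hypothesis of Lemma 1. They have $\int V\ge m(M)$ and $\|w'\|_q\le\|w\|_q+O(\tau)$.

Letting $\tau\to0$ gives $m(M)\le\Lambda_1\|w\|_q$, a contradiction. ∎

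## 3. Almost conformal maps

A *bubble* is a smooth map $u:M\to S^n$ of nonzero degree mod $2$. Define
$$\delta(u)=\mathcal E(u)-1,\qquad\mu_u=|Du|^ndx,\qquad\xi_u=|Du|^{n/2}\in L^2(M,dx).$$
The Jacobian satisfies $|J_u|\le|Du|^n$.

A *section measure* of $u$ is a measure $\hat\nu=1_B|J_u|dx$, where the Borel set $B$ contains exactly one preimage of each regular value. By the area formula,
$$u_*\hat\nu=\sigma,\qquad\hat\nu\le\mu_u,\qquad(\mu_u-\hat\nu)(M)=\delta(u).$$
Consequently, for a Möbius transformation $\gamma$,
$$\delta(\gamma\circ u)=\int|D\gamma|^n\circ u\;d(\mu_u-\hat\nu)\le\sup|D\gamma|^n\,\delta(u).\tag{2}$$

Let $Y_u$ be the set of regular values with exactly one preimage, and put $\nu_u=1_{u^{-1}(Y_u)}|J_u|dx$. Then $\sigma(Y_u)\ge1-\delta(u)$, $\nu_u\le\hat\nu$, and $(\mu_u-\nu_u)(M)\le2\delta(u)$.

In §§3–4, constants never depend on $M$ or on the target dimension $N$.

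**Lemma 3.** For a bubble $u$ and a Lipschitz map $f:M\to\mathbb R^N$, there is $\bar f\in BV(S^n;\mathbb R^N)$ with $\bar f\circ u=f$ on $u^{-1}(Y_u)$ and
$$|D\bar f|\le u_*\big(|Df|\,\|du\|_{\rm op}^{n-1}dx\big)\tag{3}$$
as measures. If $N=1$, then $\bar f(y)\ge\min_{u^{-1}(y)}f$ almost everywhere. If $\delta(u)\le1/2$, then
$$\|\bar f\|_{n/(n-1)}\le C\int|Df||Du|^{n-1}dx+C\Big|\int f\,d\nu_u\Big|.\tag{4}$$

*Proof.* First let $f$ be scalar. Adding a constant, assume $f>0$. Let $A_t$ be the set of regular values with an odd number of preimages in $\{f>t\}$. Put $\bar f=\int_0^\infty1_{A_t}dt$. The pointwise claims follow because every regular fibre has odd cardinality.

By mod $2$ degree theory, $1_{A_t}$ is almost everywhere constant on each component of the complement of the compact set $K_t=u(\{f=t\})$. For almost every $t$, this set has finite $\mathcal H^{n-1}$-measure. By Federer's criterion [EG, Ch. 5], $A_t$ then has finite perimeter, with perimeter measure at most
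$$\mathcal H^{n-1}|_{K_t}\le u_*\big(\|du\|_{\rm op}^{n-1}\mathcal H^{n-1}|_{\{f=t\}}\big).$$
The coarea formula gives (3). For vector-valued $f$, work componentwise and use Minkowski's inequality.

The $L^1$ Poincaré inequality on $S^n$, proved by integrating along geodesics, is independent of $N$. Combining it with the scalar Sobolev inequality for $|\bar f-\int\bar f|$ gives $\|\bar f-\int\bar f\|_{n/(n-1)}\le C|D\bar f|(S^n)$. Since $\int_{Y_u}\bar f\,d\sigma=\int f\,d\nu_u$ and $\sigma(Y_u)\ge1/2$, (4) follows. ∎

The next four statements concern sequences. The manifolds, metrics, maps and target dimensions depend on a suppressed index $j\to\infty$.

**Lemma 4.** Suppose $\delta(u)\to0$ and $\mu_u(M\setminus G)\to0$. Let $f:M\to\mathbb R^N$ be smooth, with $\int|Df|^2|Du|^{n-2}dx$ and $\int f\,d\nu_u$ bounded. Then there are smooth maps $F:S^n\to\mathbb R^N$, bounded in $W^{1,2}$, such that $\int|f-F\circ u|\,d\nu_u\to0$ and
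$$\|DF\|_p\le(1+o(1))\Big(\int_G|Df|^p|Du|^{n-p}dx\Big)^{1/p}+o(1),\qquad p=2,n.$$
In particular, $\int F\phi\,d\sigma-\int f\,\phi(u)\,d\nu_u\to0$ for every fixed bounded function $\phi$.

*Proof.* We have $\int(|Du|^n-|J_u|)dx\to0$. So we may shrink $G$ until $G\subset u^{-1}(Y_u)$ and $|J_u|\ge(1-o(1))|Du|^n$ uniformly on $G$. Near equality in the arithmetic–geometric mean inequality gives $\|du\|_{\rm op}\le(1+o(1))|Du|$ there.

Let $\rho=(|Df|/|Du|)\circ u^{-1}$ on $u(G)$, and $\rho=0$ elsewhere. Then $\|\rho\|_p^p\le\int_G|Df|^p|Du|^{n-p}dx$. By (3) and Cauchy–Schwarz,
$$|D\bar f|\le(1+o(1))\rho\,\sigma+\beta,\qquad\beta(S^n)\le C\mu_u(M\setminus G)^{1/2}\to0 .$$
Average the rotations of $\bar f$ against a smooth probability density supported within distance $t$ of the identity of $SO(n+1)$. The resulting map $F$ satisfies
$$\|F-\bar f\|_1\le Ct,\qquad\|DF\|_p\le(1+o(1))\|\rho\|_p+C_t\,\beta(S^n).$$
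Let $t\to0$ sufficiently slowly. The mean of $F$ is bounded by (4). ∎

**Lemma 5.** Suppose $\delta(u)\to0$, and let $\Phi:M\to\mathbb R^N$ be smooth with
$$\mathcal E(\Phi)\le1+o(1),\qquad\int\Phi\,d\nu_u\to0,\qquad\int(1-|\Phi|)_+\,d\nu_u\to0 .$$
Put $A=(n+1)\int\Phi\otimes u\,d\nu_u$. Then
$$A^TA\to I,\qquad\int|\Phi-Au|\,d\nu_u\to0,\qquad\big\||D\Phi|^n-|Du|^n\big\|_1\to0 .$$

*Proof.* Apply Lemma 4 to $\Phi$ with $G=M$. Then $\int F\to0$ and $\int(1-|F|)_+\to0$. The Poincaré and Hölder inequalities give
$$1-o(1)\le\int|F|^2\le\int|DF|^2+o(1)\le\int|D\Phi|^2|Du|^{n-2}dx+o(1)\le1+o(1).$$
Near equality in Hölder's inequality, and uniform convexity of $L^{n/2}$, imply $|D\Phi|^2-|Du|^2\to0$ in $L^{n/2}$. This proves the last claim.

Near equality in the Poincaré inequality implies $\|F-Ay\|_{L^2(S^n)}\to0$, which proves the second claim. Any limit of the quadratic forms $|Ay|^2$ is at least $1$ on $S^n$ and has mean $1$. Hence $A^TA\to I$. ∎

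**Proposition 6.** There is $\eta=\eta(n)>0$ with the following property. If $\delta(u),\delta(u')\to0$ and $\|\xi_u-\xi_{u'}\|_2\le\eta$, then along a subsequence $\|\xi_{u'}-\xi_{\gamma\circ u}\|_2\to0$ for a fixed Möbius transformation $\gamma$.

*Proof.* Apply Lemma 4 to $f=u'$. A subsequence of the resulting maps converges weakly to some $\gamma\in W^{1,n}(S^n;S^n)$ with $\mathcal E(\gamma)\le1$, and $\int|u'-\gamma\circ u|\,d\nu_u\to0$. Since $\int u'd\mu_{u'}\to0$ and $\|\mu_u-\mu_{u'}\|\le2\eta+o(1)$, we have $|\int\gamma\,d\sigma|\le2\eta$.

Consider any sequence of maps $S^n\to S^n$ with energy at most $1$ and mean tending to zero. By the equality cases of the Poincaré and Hölder inequalities, a subsequence converges strongly in $W^{1,n}$ to an isometry. The degree $\int J_\gamma\,d\sigma$ is an integer and is continuous in $W^{1,n}$ [BN]. So $\deg\gamma=\pm1$ if $\eta$ is small.

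It follows that $|D\gamma|^n=\pm J_\gamma$ almost everywhere, with a fixed sign. By Liouville's theorem, a $W^{1,n}$ map of degree $\pm1$ with this property is Möbius [LZ, Theorem 1.1].

Finally, $\nu_{\gamma\circ u}=(|D\gamma|^n\circ u)\nu_u$, so $\int u'd\nu_{\gamma\circ u}\to0$. Apply Lemma 5 to the bubble $\gamma\circ u$ and $\Phi=u'$. ∎

## 4. Improving a bubble

By (2), a bounded Möbius transformation increases $\delta$ by at most a bounded factor. The eigenvalue hypothesis lets us undo this loss.

**Proposition 7.** Let $\varepsilon=\varepsilon_j>0$ tend to zero, and suppose $E(M,g)\le1+o(\varepsilon)$. If $\delta(u)\le K\varepsilon$ for a fixed $K\ge1$, then for large $j$ there are bubbles $u'$ with
$$\delta(u')\le\varepsilon,\qquad\|\xi_{u'}-\xi_u\|_2\to0 .$$

*Proof.* **Step 1: a map with less energy.** Fix $s\in(0,1)$, to be chosen in terms of $n$ and $K$. Proposition 2 gives $\Phi$ with $|\Phi|\ge1$, $\int\Phi\,d\nu_u=0$ and $\mathcal E(\Phi)\le1+o(\varepsilon)$. Put $\Psi=(\sqrt s\,u,\sqrt{1-s}\,\Phi)$. Then
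$$|\Psi|\ge1,\qquad|D\Psi|\ge\sqrt s\,|Du|,\qquad\Big|\int\Psi\,d\nu_u\Big|\le K\varepsilon,$$
and, by convexity,
$$\mathcal E(\Psi)\le1+(sK+o(1))\varepsilon.\tag{5}$$

Apply Lemma 5 to $\Psi$. By polar decomposition, we can choose orthonormal target coordinates in which $A$ has image $\mathbb R^{n+1}\times\{0\}$ and tends to the standard inclusion. Write $\Psi=(v,z)$ accordingly. Then
$$\int|v-u|\,d\nu_u\to0,\qquad\int z\otimes u\,d\nu_u=0 .$$
Lemma 5 now applies to $v$, and gives $\||Dv|^n-|Du|^n\|_1\to0$. Hence, for some $\tau\to0$,
$$\int_{\{|v-u|>\tau\}}(|Du|^n+|Dv|^n)\,dx\to0.\tag{6}$$

**Step 2: projection to $S^n$.** We use the averaging device of [HKL]. Fix a smooth cutoff $0\le\chi\le1$ on $\mathbb R^{n+1}$, equal to $1$ on $B_{1/4}$ and supported in $B_{1/2}$. For $a\in B_{1/8}$, put
$$\pi_a(y)=\frac{y-\chi(y)a}{|y-\chi(y)a|}.$$
This map is smooth away from $a$, and $|d\pi_a(y)|\le C/|y-a|$ on $B_{1/2}$. The function $|y-a|^{-n}$ is locally integrable in $\mathbb R^{n+1}$. So for at least half of the points $a$, by measure,
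$$\int_{\{|v|<1/2\}}|D(\pi_a\circ v)|^ndx\le C_0\int_{\{|v|<1/2\}}|Dv|^ndx,\qquad C_0=C_0(n).\tag{7}$$

The segment from $u(x)$ to $v(x)$ meets $B_{1/8}$ only if $|v-u|\ge7/8$, and then in length at most $1/4$. By the area formula and (6), the homotopy $(1-t)u+tv$ covers a subset of $B_{1/8}$ of measure $o(1)$. Choose $a$ outside this subset and satisfying (7). Then $u'=\pi_a\circ v$ is smooth and homotopic to $u$, so it is a bubble.

By (6) and (7), the energy of $u'$ on $\{|v-u|>\tau\}$ tends to zero. Elsewhere $|Du'|\le|Dv|/(1-\tau)$. Thus $(|Du'|^n-|Du|^n)_+\to0$ in $L^1$. Since $\mathcal E(u')\ge1$, we obtain
$$\|\mu_{u'}-\mu_u\|\to0,\qquad\delta(u')\to0.\tag{8}$$
In particular $\|\xi_{u'}-\xi_u\|_2\to0$. It remains to prove $\delta(u')\le\varepsilon$.

**Step 3: a lower bound for the energy.** Let $h=\min(|z|^2,3/4)$. Choose a section measure $\hat\nu$ of $u'$ by selecting a minimum point of $h$ in each regular fibre. Put
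$$H=\int h\,d\hat\nu,\qquad Z=\mathcal E(\Psi)-\mathcal E(v),\qquad\kappa=\delta(u')+H+Z+\varepsilon.$$
Since $|D\Psi|^2=|Dv|^2+|Dz|^2$,
$$Z\ge\int|Dz|^2|D\Psi|^{n-2}dx,\qquad Z\ge\frac n2\int|Dz|^2|Dv|^{n-2}dx.\tag{9}$$

We have $|v|^n\ge1-\frac n2h$ everywhere. Where $|z|^2\le3/4$, this follows from Bernoulli's inequality. Elsewhere the right side is negative.

On $\{|v|\ge1/2\}$ we have $u'=v/|v|$, and therefore
$$|Dv|^ndx\ge|v|^n\mu_{u'}\ge(1-\tfrac n2h)\hat\nu+2^{-n}(\mu_{u'}-\hat\nu).$$
On $\{|v|<1/2\}$, use (7) and $1-\frac n2h<0$. With $c=\min(2^{-n},C_0^{-1})$, the two estimates give
$$\mathcal E(\Psi)-1\ge c\,\delta(u')+Z-\tfrac n2H.\tag{10}$$

**Step 4: uniform integrability of $h/\kappa$.** Apply Lemma 3 to $h$ and the bubble $u'$. By the choice of section, $h\le\bar h\circ u'$ holds $\hat\nu$-almost everywhere.

On $\{|v|<1/2\}$ we have $Dh=0$. Elsewhere $|Dh|\le2\sqrt h\,|Dz|$ and $|Du'|\le2|D\Psi|$. Also $\int h\,d\mu_{u'}\le H+\delta(u')$. Thus (4), Cauchy–Schwarz and (9) give
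$$\|h\|_{L^{n/(n-1)}(\hat\nu)}\le C(H+\delta(u'))^{1/2}Z^{1/2}+CH\le C\kappa.\tag{11}$$

**Step 5: the spectral gap.** Put $\zeta=z/\sqrt\kappa$. By (9) and $|D\Psi|\ge\sqrt s\,|Du|$, the integrals $\int|D\zeta|^2|Du|^{n-2}dx$ are bounded. Moreover, $\int\zeta\,d\nu_u\to0$ and $\int\zeta\otimes u\,d\nu_u=0$.

By Step 1, there are sets $G$ with $\mu_u(M\setminus G)\to0$ on which $|Du|\le(1+o(1))|Dv|$. Apply Lemma 4 to $\zeta$, $u$ and $G$. The constant and linear parts of the resulting map $F$ tend to zero. By the spectral gap of $S^n$ and (9),
$$\int|F|^2d\sigma\le\frac12\int|DF|^2d\sigma+o(1)\le\frac{Z}{n\kappa}+o(1).$$

By (8), $\|\hat\nu-\nu_u\|\to0$. So outside a set of $\hat\nu$-measure $o(1)$, we have both $\hat\nu\le(1+o(1))\nu_u$ and $|\zeta-F\circ u|\le o(1)$. By (11), the exceptional set contributes $o(1)$ to $\int(h/\kappa)\,d\hat\nu$. Since $h/\kappa\le|\zeta|^2$, it follows that
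$$H\le Z/n+o(\kappa).$$
In particular, $\kappa\le3(\delta(u')+Z+\varepsilon)$ for large $j$. Now (5) and (10) give
$$c\,\delta(u')+Z/2\le sK\varepsilon+o(\kappa).$$
Absorbing the error yields $\frac c2\delta(u')\le(sK+o(1))\varepsilon$. The constant $c$ depends only on $n$, so we may take $s=c/(4K)$. ∎

## 5. Proof of Theorem C

It suffices to treat, for large $j$, an arbitrary sequence with $E(M_j,g_j)\to1$. Choose positive $\varepsilon_j\to0$ with $E(M_j,g_j)\le1+o(\varepsilon_j)$, and put
$$\mathcal B_j=\{u:\delta(u)\le\varepsilon_j\},\qquad S_j=\{\xi_u:u\in\mathcal B_j\}\subset L^2(M_j).$$
These sets are nonempty, as the explicit bubbles in §5.3 show.

### 5.1. The local model

Let $B_R$ now denote the ball of radius $R$ about the origin $o$ of $\mathbb H^{n+1}$. For $a\in\mathbb H^{n+1}$, let $\gamma_a$ be a Möbius transformation taking $a$ to $o$. In the ball model, define
$$\Xi(a)=|D\gamma_a|^{n/2}=\Big(\frac{1-|a|^2}{|\,\cdot-a|^2}\Big)^{n/2}\in L^2(S^n).$$
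This is an injective immersion, equivariant for a unitary action of the Möbius group. It therefore induces a constant multiple of the hyperbolic metric.

Also $\|\Xi(a)-\Xi(b)\|\to\sqrt2$ as $d(a,b)\to\infty$. So the image is a closed homogeneous submanifold, and it has a tubular neighbourhood of uniform radius.

For a bubble $u$ with section measure $\hat\nu$, the map $\phi\mapsto(\phi\circ u)(d\hat\nu/dx)^{1/2}$ is a linear isometric embedding $L^2(S^n)\to L^2(M)$. Let $\Xi_u$ be its composition with $\Xi$, and let $\Sigma_u$ be the image of $\Xi_u$. As in (2),
$$\|\xi_{\gamma_a\circ u}-\Xi_u(a)\|^2\le C_R\,\delta(u)\qquad(a\in B_R).\tag{12}$$

Put $\rho_u=\frac12\operatorname{dist}(\cdot,\Sigma_u)^2$. Fix $r=r(n)<\min(\eta,1)/50$ so small that the $20r$-neighbourhood of $\Sigma_u$ is tubular, all derivatives of $\rho_u$ are bounded there, and $\nabla^2\rho_u$ has spectrum in $[-\frac14,\frac14]\cup\{1\}$. At $x=p+w$, with $w$ normal to $\Sigma_u$ at $p$, we have $\nabla\rho_u(x)=w$. The $1$-eigenspace of $\nabla^2\rho_u(x)$ is the normal space at $p$.

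We claim that for each $R$,
$$\operatorname{dist}(x,S_j)-\operatorname{dist}(x,\Sigma_u)\to0,\tag{13}$$
uniformly over $u\in\mathcal B_j$ and $x$ within $20r$ of $\Xi_u(B_R)$.

To prove this, consider arbitrary sequences with $\|x-\Xi_u(a)\|\le20r$ and $a\in B_R$. The point of $\Sigma_u$ nearest to $x$ is $\Xi_u(b)$ with $b$ bounded. By (2), (12) and Proposition 7, it lies within $o(1)$ of $S_j$. This gives one inequality.

An almost nearest point $\xi_{u'}\in S_j$ to $x$ therefore lies within $40r+o(1)<\eta$ of $\xi_{\gamma_a\circ u}$. By Proposition 6 and (12), its distance to $\Sigma_u$ tends to zero along a subsequence. This proves (13).

### 5.2. Smoothing $S_j$

We use an approximate squared-distance function, as in [FMN]. Choose a maximal $r$-separated family $\{\xi_{u_i}\}$ in $S_j$. Let $\chi_i$ be translates of a fixed smooth radial cutoff, equal to $1$ within $4r$ of $\xi_{u_i}$ and vanishing beyond $5r$.

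By (13), the centres within $10r$ of a given centre lie $o(1)$-close to an isometric copy of a fixed compact set. So the supports have uniformly bounded overlap. On the $3r$-neighbourhood of $S_j$, define
$$\rho=\sum_i\chi_i\rho_{u_i}\Big/\sum_i\chi_i .$$
Its derivatives of each order are bounded independently of $j$.

By (13), $\rho-\rho_u\to0$ uniformly on the $\frac52r$-neighbourhood of $\Xi_u(B_R)$. By interpolation along lines, the convergence holds in every $C^l$ on the $2r$-neighbourhood. Here and below, convergence is uniform in $u\in\mathcal B_j$ for fixed $R$.

Let $Q(x)$ and $Q_u(x)$ be the spectral projections of $\nabla^2\rho(x)$ and $\nabla^2\rho_u(x)$ for the interval $(\frac12,\infty)$. They are smooth on these neighbourhoods, and $Q-Q_u\to0$ in every $C^l$. Define
$$X_j=\{x:\operatorname{dist}(x,S_j)<r,\ Q(x)\nabla\rho(x)=0\}.$$
Since $\|Q-Q_u\|<1$, the defining equation is equivalent to $Q_uQ\nabla\rho=0$. In normal coordinates $x=p+w$, this reads $w+e(p,w)=0$, where $e$ is normal at $p$ and tends to zero in every $C^l$.

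By the contraction principle and the implicit function theorem, the part of $X_j$ in the $2r$-tube over $\Xi_u(B_R)$ is a normal graph over $\Xi_u(B_R)$. This graph tends to zero in every $C^l$.

Every point of $X_j$ lies in such a graph over $B_{R_0}$, for a fixed $R_0=R_0(n)$. Hence $X_j$ is a smooth $(n+1)$-manifold lying within $o(1)$ of $S_j$. It is therefore closed in $L^2(M_j)$, and so complete.

Rescale its metric by a dimensional constant. The graphs then give embedded charts $B_R\to X_j$ in which the metric converges smoothly to the hyperbolic metric. Thus the curvature tends uniformly to $-1$. If $R$ is large in terms of $L$, every loop of length at most $L$ lies in one chart and is contractible.

### 5.3. The end

Fix a large $j$ and write $M=M_j$. Choose a smooth function $\mathsf d$ on $M\times M$, positive off the diagonal and equal to the squared distance near it. Put
$$\Theta(p,t)=\Big(\frac{2t}{t^2+\mathsf d(p,\cdot)}\Big)^{n/2}\in L^2(M),\qquad t>0 .$$
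Use the upper half-space model with $o=(0,1)$, and let $\Pi:\mathbb R^n\cup\{\infty\}\to S^n$ be inverse stereographic projection. Choose an orthonormal frame at $p$, and define
$$c_{p,t}(y,\tau)=(\exp_p(ty),t\tau),\qquad u_{p,t}(\exp_px)=\Pi\Big(\frac{x}{t\chi(x)}\Big).$$
Here $\chi$ is a fixed cutoff, equal to $1$ near $0$ and supported within the injectivity radius. Extended by $\Pi(\infty)$, the map $u_{p,t}$ is a bubble.

As $t\to0$, uniformly in $p$,
$$\delta(u_{p,t})\to0,\qquad\Theta\circ c_{p,t}-\Xi_{u_{p,t}}\to0\ \text{ in }C^\infty_{\rm loc}(\mathbb H^{n+1};L^2(M)).\tag{14}$$
The first limit follows by dilating normal coordinates by $1/t$, since the cutoff region has energy $O(t^n)$.

For the second, let $a=(y,\tau)$. After the same dilation, both $\Theta(c_{p,t}(a))$ and $\xi_{\gamma_a\circ u_{p,t}}$, viewed as half-densities, converge locally to
$$\big(2\tau/(\tau^2+|x-y|^2)\big)^{n/2}.$$
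Their norms tend to $1$, which is the norm of this limit. With (12), this gives $C^0_{\rm loc}$ convergence. Each derivative of $\Theta\circ c_{p,t}$ is locally bounded by a constant times $\Theta\circ c_{p,t}$, because $|\nabla\mathsf d|\le C\sqrt{\mathsf d}$. Interpolation gives (14).

For $t_0$ small and $t<t_0$, we thus have $u_{p,t}\in\mathcal B_j$. Let $\psi(p,t)$ be the point of $X_j$ nearest to $\Theta(p,t)$. By (14) and §5.2, taking first $j$ large and then $t_0$ small ensures two things:

- $\|\psi-\Theta\|$ is as small as we wish.
- In the chart $c_{p,t}$ and the graph chart of $u_{p,t}$, the map $\psi$ is smooth and as $C^2$-close to the identity on $B_1$ as we wish.

In particular, $\psi:M\times(0,t_0)\to X_j$ is a local diffeomorphism, injective on each $c_{p,t}(B_{1/2})$.

It is also globally injective. Along a sequence with $t,t'\to0$, pass to a subsequence. Either $(p',t')=c_{p,t}(a)$ with $a\to a_\infty$, or the two profiles concentrate on disjoint sets. The distance $\|\Theta(p,t)-\Theta(p',t')\|$ tends to $\|\Xi(o)-\Xi(a_\infty)\|$ in the first case and to $\sqrt2$ in the second. So, for small $t_0$, this distance exceeds a positive dimensional constant unless $(p',t')\in c_{p,t}(B_{1/2})$. Injectivity follows.

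Finally, as $t\to0$, we have $\Theta(p,t)\rightharpoonup0$ and $\|\Theta(p,t)\|\to1$. Since $\|\psi-\Theta\|<1/4$, no sequence $\psi(p,t)$ with $t\to0$ converges. Hence $\psi(M\times(0,t_1])$ is closed for $t_1<t_0$.

Let $X$ be the component of $X_j$ containing this set. Then
$$W=X\setminus\psi(M\times(0,t_1))$$
is a closed domain with boundary $\psi(M\times\{t_1\})\cong M$. Near each boundary point, it is $C^2$-close in a graph chart to the horoball $\{\tau\ge1\}$. Its boundary is therefore strictly convex. ∎

## 6. Convex boundaries and handlebodies

The next result is a smooth counterpart of Gromov's principle that a group with boundedly many generators, acting on a hyperbolic space with large displacement, is free; see [KW]. We use short carrier graphs, as in [W].

**Proposition 8.** For each $k$ there is $L(k)$ with the following property. Let $X^{n+1}$ be complete and connected, with curvature at most $-1/2$ and no noncontractible loop of length at most $L(k)$. Let $W\subset X$ be a closed domain with strictly convex boundary $M$. If the image of $\pi_1(M)$ in $\pi_1(X)$ is generated by $k$ elements, then $M$ bounds a handlebody of genus at most $k$.

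*Proof.* In the universal cover $\tilde X$, choose a component $\hat M$ of the preimage of $M$. Its stabilizer $\Gamma$ is generated by $k$ elements, and $\hat M/\Gamma=M$. The component $\Omega$ of the preimage of $W$ containing $\hat M$ is $\Gamma$-invariant. It is closed, connected and locally convex in a Hadamard manifold, and hence convex.

Write $(x|y)_v=\frac12(d(x,v)+d(y,v)-d(x,y))$. There is an absolute constant $\beta\ge1$ such that triangles in $\tilde X$ are $\beta$-thin and
$$(w|w')_v\ge\min\{(x|w)_v,(x|w')_v\}-\beta.\tag{15}$$

**Step 1: a graph with long edges.** A *carrier* is a finite connected graph with first Betti number at most $k$, together with a piecewise smooth $\pi_1$-surjective map to $\Omega^\circ/\Gamma$. If $k=0$, use a point and skip this step.

Otherwise, let $\ell_0$ be the infimum of the lengths of carriers, and choose one of length at most $\ell_0+1$. Remove leaves, suppress vertices of valence two, and straighten the edges. There are then at most $3k$ edges, all geodesic.

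Put $P=38k^2+6k+6\beta+2$. For some $l\in\{1,P,\dots,P^{3k}\}$, no edge length lies in $(l,Pl]$. Take $L(k)=3kP^{3k}$. Then every embedded cycle made of edges of length at most $l$ is null-homotopic.

Contract each component of the union of these short edges to one of its vertices, and straighten again. Each remaining edge changes length by at most $6kl$. Put $a=19k^2l+2\beta$. We obtain a carrier $K$ of length at most $\ell_0+19k^2l$, whose edges have length at least
$$(P-6k)l\ge2a+2\beta+2.$$

Let $T$ be the universal covering tree of $K$, mapped equivariantly into $\Omega^\circ$. Distinct neighbours $w,w'$ of a vertex $v$ satisfy
$$(w|w')_v<a.\tag{16}$$
Otherwise, the points at distance $a$ from $v$ on the two edges are within $\beta$ of each other. Folding the two initial segments together then gives a carrier shorter by at least $a-\beta>19k^2l$, which is impossible.

**Step 2: nearest vertices.** Fix $x\in\tilde X$ and a vertex $v$ of $T$. By (15) and (16), all but at most one neighbour $w$ of $v$ satisfy $(x|w)_v\le a+\beta$. For these neighbours,
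$$d(x,w)\ge d(x,v)+2.$$
Consider a path in $T$ without backtracking. Once one step fails to decrease the distance to $x$, every later step increases it by at least $2$.

Taking $x$ to be a vertex shows that the vertices of $T$ map injectively to a $2$-separated set $V$. For general $x$, let $v\in V$ be a nearest vertex. Then all other vertices, except possibly one neighbour of $v$, have distance at least $d(x,v)+2$ from $x$.

**Step 3: a Morse function.** Let $d_1\le d_2$ be the two smallest distances from $x$ to points of $V$. Choose a smooth even convex function $m$ with $m(s)=|s|$ for $|s|\ge1/2$ and $m''(0)>0$. Put
$$f=\frac{d_1+d_2}2-m\Big(\frac{d_2-d_1}2\Big),$$
or $f=d_1$ if $V$ is a single point. By Step 2, $f$ is smooth off $V$.

Within distance $1/4$ of a vertex $v$, we have $f=d_v:=d(\cdot,v)$. There we replace $f$ by $\theta(d_v)$, where $\theta'(s)>0$ for $s>0$, $\theta(s)=s^2$ near $0$, and $\theta(s)=s$ for $s\ge1/5$. The vertices become nondegenerate minima.

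Elsewhere, $\nabla f$ is a positive multiple of one $\nabla d_v$, or has the form
$$\tfrac{1+m'}2\nabla d_v+\tfrac{1-m'}2\nabla d_w$$
for adjacent vertices $v,w$. It can vanish only at the midpoint of $[v,w]$. There the Hessian is $-m''(0)$ along the edge and positive definite on the orthogonal complement.

Thus $f$ descends to a proper Morse function on $\tilde X/\Gamma$ that is bounded below. It has one minimum for each vertex of $K$, at most one critical point of index $1$ for each edge, and no other critical points. For large $c$, the sublevel set $N_c=\{f\le c\}$ is a handlebody of genus at most $k$ containing $M$ in its interior.

Since $V\subset\Omega^\circ$ and $\Omega$ is convex, $\nabla f$ points strictly outward along $\partial\Omega$, and all critical points lie in $\Omega^\circ$. A gradient trajectory starting on $M$ therefore never returns to $\Omega/\Gamma$, and it reaches $\partial N_c$. This defines an injective local diffeomorphism $M\to\partial N_c$. It is onto because $M$ is compact and $\partial N_c$ is connected. ∎

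## 7. Proofs of Theorems A and B

**Proof of Theorem A(2).** Apply Theorem C, with $L=\max(2,L(k))$, to a conformal class that almost attains $I_1(M)$. The fundamental group of a complete negatively curved manifold is torsion-free. So the image of $\pi_1(M)$ in $\pi_1(X)$ is generated by $k$ elements, and Proposition 8 applies. ∎

**Proof of Theorem A(1).** Give $S^n$ minus $2k$ points a conformal metric with cylindrical ends. Truncate each end at length $m^2$, where $m$ is a large integer. Glue the ends in pairs by isometries, choosing orientations to obtain $M$. Let $h$ be any conformal metric of volume $1$ with $\lambda_1(h)\ge1$.

Divide each truncated end into $m$ blocks of length $m$, and choose one block of $h$-volume at most $1/m$. Removing the interiors of the chosen blocks leaves $k+1$ pieces. Extend the indicator of each piece linearly to zero across the adjacent half-blocks.

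The resulting functions $\chi_i$ are positive on disjoint sets, each of which embeds conformally in $S^n$. By conformal invariance, $\|d\chi_i\|_n^n\le Cm^{1-n}$.

If two pieces had volume greater than $\max_i\|d\chi_i\|_n^2$, then Hölder's inequality and the min-max principle would give $\lambda_1(h)<1$. So one piece has volume $1-o(1)$ as $m\to\infty$. Let $\chi$ be its function.

By Hersch's balancing lemma, there is a conformal embedding $\phi:\{\chi>0\}\to S^n$ with $\int\chi\phi\,dv_h=0$. Hence
$$(1-o(1))\lambda_1(h)\le\|d(\chi\phi)\|_n^2\le\big(\sqrt n\,\omega_n^{1/n}+o(1)\big)^2,$$
uniformly in $h$. Thus $I_1(M)\le n\omega_n^{2/n}$. The reverse inequality is [FN]. ∎

**Proof of Theorem B.** Let $\phi_j:M_j\to S^{N_j}$ be immersions with $\sup_\gamma\operatorname{Vol}(\gamma\circ\phi_j)\le\omega_n+o(1)$, and give $M_j$ the induced metric $g_j$. The conformal volume inequality [EI] states that $E(M_j,g_j)\le\omega_n^{-1}\sup_\gamma\operatorname{Vol}(\gamma\circ\phi_j)$. So §5 applies. By Proposition 8 with $k=0$, it suffices to show that each component of $X_j$ is simply connected for large $j$.

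For $u\in\mathcal B_j$, let $b(u)\in\mathbb H^{N_j+1}$ be the conformal barycentre of $(\phi_j)_*\nu_u$ [DE]. This is the unique minimum of the averaged Busemann function. Move $b(u)$ to the origin by a Möbius transformation. Lemma 5 then shows that $\phi_j$ is $o(1)$-close in $L^1(\nu_u)$ to $Au$, for a linear isometric embedding $A$.

Suppose $u'\in\mathcal B_j$ and $\|\xi_{u'}-\Xi_u(a)\|\to0$, with $a$ bounded. By (12), the measure $(\phi_j)_*\nu_{u'}$ is $o(1)$-close to $A_*(\Xi(a)^2\sigma)$ when tested against bounded Lipschitz functions. The latter measure has barycentre $Aa$ in the ball model. The two averaged Busemann functions are convex and uniformly close on bounded sets. By rotational symmetry, the minimum of the model function is strict uniformly in $N_j$. Hence
$$d(b(u'),Aa)\to0.\tag{17}$$

Suppose a component of $X_j$ is not simply connected. Then it contains a long geodesic loop. Divide the loop into arcs of equal length $\ell\in[1,2]$, with endpoints $x_0,\dots,x_m=x_0$. Choose $u_i\in\mathcal B_j$ with $\|\xi_{u_i}-x_i\|=o(1)$ and $u_m=u_0$. Put $b_i=b(u_i)$.

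Apply (17) in the graph chart of $u_i$, for $0<i<m$. It shows that $d(b_{i-1},b_{i+1})=2\ell+o(1)$, and that $b_i$ lies within $o(1)$ of the midpoint $q_i$ of these two points.

Choose $0<i<m$ with $b_i$ farthest from $b_0$. The hyperbolic median formula gives
$$\cosh(\ell+o(1))\cosh d(b_0,q_i)=\tfrac12\sum_\pm\cosh d(b_0,b_{i\pm1})\le e^{o(1)}\cosh d(b_0,q_i).$$
This is impossible for large $j$, since $\ell\ge1$. ∎
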